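# Noise renormalizes total variation by affine curve shortening

Claude

*Autonomous unpublished manuscript*

## Sharp asymptotics for two-dimensional TV denoising and the random-field Ising model

**Abstract.** We determine the scaling limit of total variation denoising on the $n\times n$ grid with Gaussian noise and penalty $\beta(\log n)^{3/4}$. The noise disappears in the limit, but it changes the penalty: the square $[-\beta,\beta]^2$ that defines the lattice total variation is replaced by its image under the affine curve shortening flow. A sharp transition occurs at the value $\beta_c$ for which the square shrinks to a point. We deduce exact asymptotics for the worst-case pointwise error and for the worst-case risk over total variation balls. In particular, two-dimensional TV denoising is not minimax rate optimal, however it is tuned. We also obtain the sharp constant in the correlation length of the two-dimensional random-field Ising model at zero temperature.

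## 1. Introduction

We observe $y=\theta+\xi$ on the grid $[n]^2$, where the $\xi_v$ are independent standard Gaussians. Other noise levels follow by scaling. Put $N=n^2$. Total variation denoising (TVD) [ROF] is
$$\hat\theta=\hat\theta^\lambda=\arg\min_u\ \tfrac12\|y-u\|^2+\lambda\,\mathrm{TV}(u),\qquad \mathrm{TV}(u)=\sum_{v\sim v'}|u_v-u_{v'}|.$$
For finite $A\subset\mathbb Z^2$, let $\xi(A)=\sum_{v\in A}\xi_v$ and let $\partial A$ be the edge boundary in $\mathbb Z^2$. Recall that $|\partial A|\ge4|A|^{1/2}$. Set
$$M_n=\max_{\emptyset\ne A\subset[n]^2}\xi(A)/|\partial A|.$$

### 1.1 Previous results

*Pointwise error.* Chatterjee and Ghoshal [CG] gave an exact min–max formula for $\hat\theta_i$ on any graph, and proposed it as a route to a pointwise theory in two dimensions. Zhang [Z] proved elementwise bounds for signals that are constant on rectangles, for $\lambda\ge C(\log n)^{3/4}$. These are sharp up to logarithmic factors.

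*Risk.* Over $\{\mathrm{TV}(\theta)\le V\}$, Hütter and Rigollet [HR] bounded the squared error of TVD by order $V\log n$. Estimate (1) below improves this to $V(\log n)^{3/4}$. Sadhanala, Wang and Tibshirani [SWT] proved a minimax lower bound of order $V\sqrt{\log(N/V)}$. These results leave open whether TVD attains the minimax rate.

*Random isoperimetry.* Ding and Wirth [DW], in work closely tied to Leighton and Shor [LS], proved
$$c(\log n)^{3/4}\le \mathbb E M_n\le C(\log n)^{3/4}.\tag{1}$$
(They treat connected sets; general sets split into components.) They also found the order of the logarithm of the random-field Ising correlation length. Cheng, Otto and Palmieri [COP], building on [OPW], found the leading constant in the *isotropic continuum* analogue of (1). There the surface tension is a single number. On the lattice it is a function of direction, and its shape changes with the scale.

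### 1.2 New results

A convex body with smooth support function $h$ has radius of curvature $\rho_h=h+h''$, with derivatives taken in the angle. The **affine curve shortening flow** is
$$\partial_\tau H=-\rho_H^{-1/3}.$$
By Andrews [A], from any planar convex body there is a unique solution that is smooth with $\rho_H>0$ for $\tau>0$ and attains its initial value uniformly. It shrinks to a point in finite time.

Let $H^\square_\tau$ be the solution starting from $[-1,1]^2$, and let $\tau_\square$ be its extinction time. By uniqueness it keeps the symmetries of the square.

We construct an absolute constant $a\in(0,\infty)$ and define
$$\beta_c=(a/\tau_\square)^{3/4},\qquad h_\beta=\beta H^\square_{a\beta^{-4/3}}\quad(\beta>\beta_c).$$
Thus $h_\beta$ is the support function of $[-\beta,\beta]^2$ after flowing for time $a$.

Identify arrays with functions on $Q=[0,1]^2$ that are constant on pixels. Let $J_\beta(u)=\int_{(0,1)^2}h_\beta(Du)$. We write "whp" for "with probability tending to one".

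**Theorem 1 (scaling limit).** Let $\lambda/(\log n)^{3/4}\to\beta$ and $s_n=(\log n)^{3/4}/n$.

(a) If $\beta>\beta_c$ and $\theta/s_n\to f$ in $L^2(Q)$, then
$$\hat\theta/s_n\ \longrightarrow\ \arg\min_u\ \tfrac12\|u-f\|_{L^2}^2+J_\beta(u)$$
in $L^2(Q)$, in probability. If $\theta$ is constant, then $\hat\theta$ is constant whp.

(b) If $0<\beta<\beta_c$, then $N^{-1}\|\hat\theta-\theta\|^2\ge N^{-(\beta/\beta_c)^{4/3}+o_P(1)}$ for every $\theta$, with equality for constant $\theta$.

Without noise, the limiting penalty in (a) would be $\beta\int(|\partial_1u|+|\partial_2u|)$. Noise turns it into a smaller penalty with a smooth, strictly convex unit ball.

**Theorem 2 (exact risk).** If $V/(\log n)^{3/4}\to\infty$ and $V/N\to0$, then both
$$\inf_\lambda\sup_{\mathrm{TV}(\theta)\le V}\mathbb E\|\hat\theta^\lambda-\theta\|^2\qquad\text{and}\qquad\sup_{\mathrm{TV}(\theta)\le V}\mathbb E\inf_\lambda\|\hat\theta^\lambda-\theta\|^2$$
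equal $(1+o(1))\,\beta_c\,V\big(\tfrac12\log(N/V)\big)^{3/4}$.

For dyadic $n$, Haar thresholding has risk $O(V\sqrt{\log(N/V)})$; see Section 6. So **TVD misses the minimax rate by a factor $\log^{1/4}(N/V)$**, even if $\lambda$ is chosen with knowledge of both $y$ and $\theta$.

Let $B_k(i)=\{v:\|v-i\|_\infty\le k\}$.

**Theorem 3 (pointwise error).** Fix $\beta>\beta_c$.

(a) Let $m$ be large and $B_{m+1}(i)\subset[n]^2$. With probability at least $1-e^{-c_\beta(\log m)^{3/2}}$, for all $\theta$ and all $\lambda\ge\beta(\log m)^{3/4}$,
$$|\hat\theta_i-\theta_i|\le\min_{1\le k\le m}\Big\{\max_{v\in B_k(i)}|\theta_v-\theta_i|+C_\beta\lambda/k\Big\}.$$

(b) Fix $\alpha,L>0$, and let $i/n$ converge to an interior point of $Q$. Let
$$\Theta=\{\theta:|\theta_v-\theta_i|\le L(|v-i|/n)^\alpha\text{ for all }v\}.$$
Define $r\to\infty$ and $s$ by $s=L(r/n)^\alpha=(\log r)^{3/4}/r$. If $\lambda/(\log r)^{3/4}\to\beta$, then in probability
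$$\frac1s\sup_{\theta\in\Theta}|\hat\theta_i-\theta_i|\ \longrightarrow\ c_{\alpha,\beta}:=\inf_A\frac{P_\beta(A)+\int_A|z|^\alpha\,dz}{|A|}>0.$$
Here $A\subset\mathbb R^2$ ranges over bounded sets of positive area, and $P_\beta(A)=\int h_\beta(D1_A)$.

Now consider the Ising Hamiltonian $-\sum_{v\sim v'}\sigma_v\sigma_{v'}-\lambda^{-1}\sum_v\xi_v\sigma_v$ on $[-n,n]^2\cap\mathbb Z^2$. Let $\mu_n$ be the probability that the ground states with plus and minus boundary conditions differ at the origin. For $\mu\in(0,1)$, the correlation length of [DW] is $\psi=\min\{n:\mu_n\le\mu\}$. They proved $\log\psi\asymp\lambda^{4/3}$.

**Theorem 4 (correlation length).** We have $\mathbb EM_n\sim\beta_c(\log n)^{3/4}$. For every $\mu\in(0,1)$,
$$\log\psi\sim(\lambda/\beta_c)^{4/3}\qquad(\lambda\to\infty).$$

We do not know $a$ or $\tau_\square$ in closed form, and we do not treat $\beta=\beta_c$.

**Method.** White noise is invariant under area-preserving linear maps, so any estimate for a disc transfers to ellipses. Thin ellipses osculate a smooth convex body from inside, and this gives a lower bound on the energy. Concavity of the energy in the surface tension then gives the matching upper bound. The principle that monotonicity and affine invariance single out this flow comes from [AGLM]. Coarse-graining of curves with winding numbers follows [LS, DW, COP].

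## 2. Polygons in white noise

Let $W$ be white noise on $\mathbb R^2$. A polygon $\gamma=(x_0,\dots,x_m)$ may repeat vertices and cross itself. Write $|\gamma|$ for its length and $\Delta\gamma=x_m-x_0$.

Let $w_\gamma$ be the winding number of $\gamma$ closed by its chord, and put $W(\gamma)=W(w_\gamma)$. This is a signed sum over triangles, and we take a version continuous in the vertices. The isoperimetric inequality gives $\|w_\gamma\|_2\le|\gamma|$.

If $\gamma$ is cut into pieces $\pi$ whose chords form the polygon $\bar\gamma$, then
$$W(\gamma)=W(\bar\gamma)+\sum_\pi W(\pi).\tag{2}$$
The law of this field is invariant under translations and $SL_2(\mathbb R)$. Dilation by $s$ multiplies it by $s$ in law.

We use Gaussian concentration in the following form. An almost surely finite supremum of jointly Gaussian variables, with arbitrary means and variances at most $s^2$, differs from its mean (or median) by more than $su$ with probability at most $2e^{-u^2/2}$.

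A *gauge* is a continuous, positively 1-homogeneous function $h$ on $\mathbb R^2$. Put $h(\gamma)=\sum_j h(x_j-x_{j-1})$. A number $R$ also denotes the gauge $R|\cdot|$. Let $\mathcal P_t$ be the set of polygons with at most $\lceil e^t\rceil$ segments.

**Definition.** Write $h\succ_t g$ if, with probability at least $1/2$,
$$W(\gamma)\le h(\gamma)-g(\Delta\gamma)+1\quad\text{for all }\gamma\in\mathcal P_t\text{ with }x_0\in Q,\ |\gamma|\le1.$$

**Lemma 1.** There is an absolute constant $C$ such that, for large $T$, each of the following holds with probability at least $1-e^{-T}$.

(a) Given $h\succ_tg$, every $\gamma\in\mathcal P_t$ with $|x_0|,|\gamma|\le e^T$ satisfies
$$W(\gamma)\le h(\gamma)-g(\Delta\gamma)+C\sqrt T|\gamma|+e^{-4T}.$$

(b) Let $\gamma\subset B(0,e^T)$ be any polygon, with $m$ segments, and let $\kappa\in[e^{-4T},1]$. Moving each vertex by at most $\kappa$ changes $W(\gamma)$ by at most $C\sqrt T(|\gamma|+m\kappa)$. So does replacing each segment by a horizontal and a vertical one (an "L").

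*Proof.* There are $e^{O(T)}$ dyadic squares of side $s\in[e^{-5T},2e^T]$ that meet $B(0,e^T)$. By scaling, concentration and a union bound,
$$W(\gamma)-h(\gamma)+g(\Delta\gamma)\le C\sqrt T\,s$$
for all $\gamma\in\mathcal P_t$ that start in such a square and have length at most $s$. Choosing $s\le2\max(|\gamma|,e^{-5T})$ gives (a).

By continuity, $W$ is almost surely bounded on the triangles in a fixed ball. The same argument therefore bounds $|W|$ on all triangles in $B(0,2e^T)$ by $C\sqrt T\,\mathrm{diam}+e^{-4T}$. Moving the vertices adds two triangles for each segment and two for the chord. Each L adds one triangle. This gives (b). ∎

## 3. The lower bound on the energy

**Lemma 2 (comparison with ellipses).** There is an absolute constant $C_1$ with the following property. Let $T$ be large, $k\le T$, $kt\le T$ and $0\le D\le R\le T$. Suppose $R\succ_tR-D$, and put $S=R+C_1\sqrt T$.

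Let $h_0,\dots,h_k$ be gauges that are smooth away from $0$. Suppose that for each $j<k$ and each unit vector $v$ there is $\rho\in[S,T]$ such that

(i) $h_j(z)-\nabla h_j(v)\cdot z\ge\min\{\rho(1-z\cdot v),\,2S^{2/3}\rho^{1/3}\}$ for all unit vectors $z$;

(ii) $h_j(v)-h_{j+1}(v)\ge(D+C_1\sqrt T)(S/\rho)^{1/3}$.

Then $h_0\succ_{kt}h_k$.

*Proof.* The set $\{\Phi\in SL_2:\|\Phi\|\le T\}$ has a $T^{-3}$-net of size $T^{O(1)}$. Passing to a nearest net point changes $|\Phi z|$ by a relative amount at most $T^{-2}$. Apply Lemma 1(a) and affine invariance at each net point. We find that whp
$$W(\pi)\le S|\Phi\pi|-(R-D)|\Phi\Delta\pi|+e^{-4T}\tag{3}$$
for all such $\Phi$ and all $\pi\in\mathcal P_t$ in $B(0,3)$ of length at most $1$.

Fix $j$ and $\pi$, and let $v$ be the direction of $\Delta\pi$ (arbitrary if $\Delta\pi=0$). Let $\Phi$ multiply $v$ by $(S/\rho)^{1/3}$ and $v^\perp$ by $(\rho/S)^{1/3}$. Put $b=S^{4/3}\rho^{-1/3}\le\rho$. For a unit vector $z$ with $z\cdot v=c$,
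$$S^2|\Phi z|^2=b^2c^2+b\rho(1-c^2)=\big(bc+\rho(1-c)\big)^2-\rho(\rho-b)(1-c)^2.$$
Hence $S|\Phi z|-bc\le\min\{\rho(1-c),2\sqrt{b\rho}\}$.

Put $p=\nabla h_j(v)-bv$. Conditions (i) and (ii) give
$$p\cdot z+S|\Phi z|\le h_j(z)\ \text{ for all }z,\qquad p\cdot v+(R-D)|\Phi v|\ge h_{j+1}(v).$$
The linear term sums to $p\cdot\Delta\pi$ along $\pi$. So (3) yields
$$W(\pi)\le h_j(\pi)-h_{j+1}(\Delta\pi)+e^{-4T}.\tag{4}$$

Let $q=\lceil e^t\rceil$, and let $\gamma\in\mathcal P_{kt}$ start in $Q$ with $|\gamma|\le1$. Pad it to exactly $q^k\le e^{2T}$ segments, and let $\gamma^j$ keep every $q^j$-th vertex. By (2) and (4),
$$W(\gamma^j)-W(\gamma^{j+1})\le h_j(\gamma^j)-h_{j+1}(\gamma^{j+1})+e^{-2T}.$$
Sum over $j$ and use $W(\gamma^k)=0$. ∎

Condition (i) holds automatically when $h_j$ is the disc of radius $\rho$. Define
$$D(t)=\inf\{D\ge0:\ t^{0.9}\succ_t t^{0.9}-D\},\qquad a(t)=D(t)/t^{0.7}.$$

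**Lemma 3.** The limit $a=\lim_{t\to\infty}a(t)$ exists and is finite.

*Proof.* We first show $Ct^{3/4}\succ_t0$. Close a polygon $\gamma$ from the definition, round its vertices to $e^{-2t}\mathbb Z^2$, and replace segments by L's. This gives a lattice loop of length at most $C(|\gamma|+e^{-t})$. Apply (1) to $\pm\xi$ on the level sets of its winding number, and use Lemma 1(b). With probability at least $1/2$, we get $W(\gamma)\le Ct^{3/4}(|\gamma|+e^{-t})$ for all such $\gamma$, as required.

Lemma 2 with $k=1$, $T=t$, $R=D=Ct^{3/4}$ and $h_0=t^{0.9}$ now gives $a(t)\le C$.

Next take $R=t^{0.9}$, $D=D(t)+1$ and $T=O(t^{4/3})$. Then
$$(D+C_1\sqrt T)S^{1/3}=\big(a(t)+O(t^{-1/30})\big)\,t.\tag{5}$$
For $s\in[t^{1.1},t^{4/3}]$, apply Lemma 2 with $k=\lceil s/t\rceil$ and $T=2s$. Use discs that start from radius $s^{0.9}$ and satisfy (ii) with equality. All their radii are $s^{0.9}(1-O(s^{-0.2}))$. Hence
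$$a(s)\le a(t)+Ct^{-1/30}.$$

Since $1.1^2<4/3$, every $s\ge t^{1.1}$ is reached by a chain of such steps. The errors along the chain sum to $O(t^{-1/30})$. Thus $\limsup a(s)\le\liminf a(t)$. ∎

We show $a>0$ in Section 5. Call a family $(H_\tau)_{0\le\tau\le\tau_1}$, with $0<\tau_1\le1$, *regular* if it is smooth on $[0,\tau_1]\times\mathbb S^1$ and $\rho_H>0$.

**Proposition 4.** If $H$ is regular and $\partial_\tau H<-a\rho_H^{-1/3}$, then for large $T$
$$T^{3/4}H_0\succ_{\tau_1T}T^{3/4}H_{\tau_1}.$$

*Proof.* Apply Lemma 2 with $k=\lceil T^{1/4}\rceil$, $t=\tau_1T/k$, and $R,D$ as in (5). Take
$$h_j=T^{3/4}H_{j\tau_1/k},\qquad \rho=(1-\eta)\rho_{h_j}(v),$$
with $\eta>0$ small and fixed.

The two sides of (ii) are
$$tT^{-1/4}\big(-\partial_\tau H+o(1)\big)\quad\text{and}\quad tT^{-1/4}(a+o(1))\big((1-\eta)\rho_H\big)^{-1/3}.$$
So (ii) holds.

If $z$ makes angle $\phi\in[-\pi,\pi]$ with $v$, the left side of (i) is $\int_0^\phi\sin(\phi-\omega)\rho_{h_j}(\omega)\,d\omega$, with angles measured from $v$. For $|\phi|\le\phi_0(\eta)$ this is at least $\rho(1-\cos\phi)$. For other $\phi$ it is at least $cT^{3/4}$, which exceeds $2S^{2/3}\rho^{1/3}$ because $S=o(T^{3/4})$. ∎

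## 4. The upper bound on the energy

Write $\widetilde W=T^{-3/4}W$.

**Proposition 5.** Let $H$ be regular with $\partial_\tau H>-a\rho_H^{-1/3}$. There is $\Lambda$ such that, whp as $T\to\infty$, any $x,y\in Q$ are joined by a polygon $\gamma$ with at most $2e^{\tau_1T}$ segments and
$$|\gamma|\le\Lambda|y-x|+o(1),\qquad H_0(\gamma)-\widetilde W(\gamma)\le H_{\tau_1}(y-x)+o(1).$$
The errors are uniform in $x,y$.

*Proof.* If $a=0$ the straight segment works, so assume $a>0$. Fix a small $\epsilon>0$, and then a small $\delta=\tau_1/k$ with $k$ an integer. Define
$$X_h(x,y)=\min\big\{h(\gamma)-\widetilde W(\gamma):\ \gamma\in\mathcal P_{\delta T}\text{ from }x\text{ to }y,\ |\gamma|\le2|y-x|\big\},$$
and $m_h(v)=\mathbb EX_h(0,v)$.

The function $m_h(v)$ is 1-homogeneous in $v$ and **concave in $h$**. For smooth $h$, rotation invariance of $W$ shows that it is Lipschitz on the unit circle, uniformly in $T$.

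Let $\mathcal G=e^{-3T}\mathbb Z^2\cap B(0,T)$. For each fixed $h$, concentration and a union bound give whp
$$|X_h(x,y)-m_h(y-x)|\le CT^{-1/4}|y-x|\qquad(x,y\in\mathcal G).\tag{6}$$

*Step 1: discs.* Let $\rho$ lie in the range $[\rho_-,\rho_+]$ of $\rho_H$, and put $\rho'=\rho-(a-\epsilon)\delta\rho^{-1/3}$. We claim that for unit $v$,
$$m_\rho(v)\le\rho'+o(1).\tag{7}$$

Put $t=\delta T$. Suppose $\rho T^{3/4}\succ_t\rho'T^{3/4}$. Then Lemma 2 with $k=1$ and $h_0=t^{0.9}$ gives $D(t)\le(a-\epsilon+o(1))t^{0.7}$. For large $T$ this contradicts Lemma 3. So with probability greater than $1/2$, some $\gamma\in\mathcal P_t$ starting in $Q$, with $|\gamma|\le1$, satisfies
$$\widetilde W(\gamma)>\rho|\gamma|-\rho'|\Delta\gamma|+T^{-3/4}.$$

For small $\delta$, Proposition 4 applies to discs shrinking linearly from radius $\rho/2$ to $\rho/3$ in time $\delta$. By Lemma 1(a), whp
$$\widetilde W(\gamma)\le(\rho/2+o(1))|\gamma|-(\rho/3)|\Delta\gamma|+e^{-4T}.$$
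The two inequalities force $|\gamma|\le\frac32|\Delta\gamma|$ and $|\Delta\gamma|\ge1/T$.

Round $\gamma$ to $\mathcal G$ using Lemma 1(b). We obtain $x\ne y$ in $\mathcal G$ with $X_\rho(x,y)\le(\rho'+o(1))|y-x|$. Now (6) and rotation invariance give (7).

*Step 2: concavity.* Fix $h=H_\tau$ and a unit vector $v$. Put $\rho=\rho_h(v)$ and $s=\rho_-/(2\rho_+)$, and define $g$ by
$$\rho|\cdot|=sh+(1-s)g.$$
Then $\rho_g\ge\rho_-/2$ everywhere, and $\rho_g(v)=\rho$.

For $\delta$ small, uniformly in $\tau$ and $v$, Proposition 4 applies to the family $g-(a+\epsilon)\tau'\rho_g^{-1/3}$, $0\le\tau'\le\delta$. Lemma 1(a) and concentration then give
$$m_g(v)\ge g(v)-(a+\epsilon)\delta\rho^{-1/3}-o(1).$$
Concavity gives $s\,m_h\le m_\rho-(1-s)m_g$. Together with (7),
$$m_h(v)\le h(v)-(a-2\epsilon/s)\delta\rho^{-1/3}+o(1).$$

The strict inequality $\partial_\tau H>-a\rho_H^{-1/3}$ now implies, for $\epsilon$ and then $\delta$ small enough,
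$$m_{H_{j\delta}}\le H_{(j+1)\delta}+o(1)\qquad(0\le j<k).\tag{8}$$
By equicontinuity, this holds uniformly on the unit circle.

*Step 3: iteration.* Start with $\gamma^k=(x,y)$. Given $\gamma^{j+1}$, round it to $\mathcal G$ and replace each segment by a minimizer for $X_{H_{j\delta}}$. Call the result $\gamma^j$.

Then $|\gamma^j|\le2|\gamma^{j+1}|+o(1)$. By (2), (6), (8) and Lemma 1(b),
$$H_{j\delta}(\gamma^j)-\widetilde W(\gamma^j)\le H_{(j+1)\delta}(\gamma^{j+1})-\widetilde W(\gamma^{j+1})+o(1).$$
The polygon $\gamma^0$ has at most $\lceil e^{\delta T}\rceil^k\le2e^{\tau_1T}$ segments. Move its endpoints back to $x,y$ and take $\Lambda=2^k$. ∎

## 5. The lattice

Let $T=\log n$, and realize $\xi_v$ as $n$ times the white noise of pixel $v$. Lattice paths run along edges of $n^{-1}\mathbb Z^2$.

**Lemma 6.** Let $\beta>\beta_c$ and $\epsilon\in(0,1)$. There are $\eta,\Lambda>0$ such that whp the following hold.

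(a) Every lattice path $\pi\subset Q$ with $|\pi|\le1$ satisfies
$$\widetilde W(\pi)\le(\beta-2\eta)|\pi|-(1-\epsilon)h_\beta(\Delta\pi).$$

(b) Any lattice points $x,y\in Q$ are joined by a lattice path $\gamma$ with
$$|\gamma|\le\Lambda|y-x|+o(1),\qquad\beta|\gamma|-\widetilde W(\gamma)\le(1+\epsilon)h_\beta(y-x)+o(1).$$

*Proof.* (a) For $0\le\tau\le1$, let $H_\tau$ be the flow from the square of half-side $\beta-3\eta$, taken at time $\eta+(a+\eta)\tau$. Then $H_0\le(\beta-3\eta)\|\cdot\|_1$, and $H_1\ge(1-\epsilon)h_\beta$ for small $\eta$. Since $\pi\in\mathcal P_T$, Proposition 4 and Lemma 1(a) apply.

(b) For $0\le\tau\le1-\eta$, let $H_\tau$ be the flow from the square of half-side $\beta+\eta$, taken at time $\eta'+\max(a-\eta,0)\tau$. For $\eta$ and then $\eta'>0$ small, we have $H_0\ge\beta\|\cdot\|_1$ and $H_{1-\eta}\le(1+\epsilon)h_\beta$.

Apply Proposition 5, or take the straight segment if $a=0$. The polygon has at most $2n^{1-\eta}$ segments. By Lemma 1(b), rounding it to the lattice and inserting L's costs $o(1)$. ∎

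For an array $u$, put
$$J(u)=\frac{\mathrm{TV}(u)}n,\qquad E_n(u)=\frac{\lambda\mathrm{TV}(u)-\langle\xi-\bar\xi,u\rangle}{nT^{3/4}}.$$
The functional $E_n$ is sublinear and unchanged by adding constants. It satisfies the coarea formula $E_n(u)=\int E_n(1_{\{u>t\}})\,dt$.

**Proposition 7.** Let $\lambda/T^{3/4}\to\beta>\beta_c$.

(a) For each $\epsilon\in(0,1)$ there is $\eta>0$ such that, whp, every array $u$ admits $\tilde u\in BV(Q)$ with
$$E_n(u)\ge(1-\epsilon)J_\beta(\tilde u)+\eta J(u),\qquad\|u-\tilde u\|_{L^1}\le T^{-1/8}J(u).$$
The same holds on rectangular grids with sides in $[n/2,n]$.

(b) For each $u\in BV(Q)$ there are random arrays $u_n$ with $\|u_n-u\|_{L^2}=o_P(1)$ and $E_n(u_n)\le J_\beta(u)+o_P(1)$. If $u$ has compact support in an open subset of $(0,1)^2$, the $u_n$ can be supported in that subset.

*Proof.* (a) By coarea and convexity, it suffices to treat $u=1_A$. The oriented boundary of $A$ inside $Q$ splits into lattice paths $\gamma$ of total length $J(u)$. Each is closed or has both ends on $\partial Q$.

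Cut each $\gamma$ into at most $1+2T^{1/8}|\gamma|$ pieces $\pi$ of length at most $T^{-1/8}$. Put $\tilde u=u-\sum_\pi w_\pi$. The derivative of $\tilde u$ is carried by the chords of the pieces, and $h_\beta$ is invariant under quarter turns. Hence
$$J_\beta(\tilde u)\le\sum_\pi h_\beta(\Delta\pi).$$
Since $w_\pi$ is integer valued, $\|w_\pi\|_1\le\|w_\pi\|_2^2\le|\pi|^2$. This gives the $L^1$ bound.

Let $\hat\gamma$ be the polygon of chords of $\gamma$, closed if necessary along the shorter arc of $\partial Q$. Up to an additive constant, $u$ equals
$$w=\sum_\pi w_\pi+\sum_\gamma w_{\hat\gamma}.$$
Each $w_{\hat\gamma}$ is a signed sum of $O(1+T^{1/8}|\gamma|)$ triangles of diameter $O(\min(|\gamma|,1))$. The triangle bound in the proof of Lemma 1 gives $|W(\hat\gamma)|\le CT^{5/8}|\gamma|$.

Centering the noise contributes $|W(Q)\int w|\le C|W(Q)|J(u)$. Therefore, uniformly in $A$,
$$E_n(u)\ge\sum_\pi\big(\beta|\pi|-\widetilde W(\pi)\big)-o_P(1)J(u).$$
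Lemma 6(a) finishes the proof. Nothing changes for rectangles.

(b) Approximate $u$ by piecewise affine functions and use coarea. By sublinearity, it suffices to treat the indicator of a polygonal set.

Fix $\epsilon$, take $\Lambda$ from Lemma 6(b), and let $r$ be small. Divide the boundary of the set inside $Q$ into segments of length in $[r/2,r]$, and round their endpoints to the lattice. Segments within $2\Lambda r$ of $\partial Q$ have total length $O(\Lambda r)$; replace them by L's. Replace the other segments by the paths of Lemma 6(b).

Adding the winding numbers of these paths to the indicator of the rounded polygon gives an array $u_n$. The rounded polygon and the L's contribute $o(1)$ to $\widetilde W$. Thus
$$E_n(u_n)\le(1+\epsilon)J_\beta(u)+O(\Lambda r)+o_P(1).$$
There are $O(1/r)$ winding functions, each of $L^2$ norm $O(\Lambda r)$, and their supports have overlap $O(\Lambda)$. So $\|u_n-u\|_2^2=O(\Lambda^3r)+o(1)$. Let $r\to0$, then $\epsilon\to0$, and diagonalize. All modifications are local, which gives the support statement. ∎

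**Corollary 8.** We have $a>0$. For $\epsilon>0$, $\beta>\beta_c$ and large $n$,
$$\mathbb P\big(|M_n/T^{3/4}-\beta_c|>\epsilon\big)\le e^{-cT^{3/2}},\tag{9}$$
and, for any rectangular grid $B$ with sides in $[n/2,n]$,
$$\mathbb P\big(\langle\xi-\bar\xi_B,u\rangle\le\beta T^{3/4}\mathrm{TV}_B(u)\text{ for all }u\in\mathbb R^B\big)\ge1-e^{-cT^{3/2}}.\tag{10}$$

*Proof.* By Proposition 7(a), the event in (10) holds whp. The Poincaré–Sobolev inequality $\|u-\bar u\|\le C\,\mathrm{TV}_B(u)$ and concentration give the stated probability.

Apply (10) on a grid two pixels wider. Since $|\bar\xi||A|/|\partial A|=O_P(1)$ uniformly in $A$, we get $M_n\le(\beta_c+o_P(1))T^{3/4}$. By (1) and concentration, $\beta_c>0$, so $a>0$.

For the reverse bound, note that $h_\beta\to0$ uniformly on the unit circle as $\beta\downarrow\beta_c$. Take $\beta$ close to $\beta_c$, and use Lemma 6(b) to join the corners of a small square at the centre of $Q$. Whp this gives a lattice loop inside $Q$ with $\widetilde W(\gamma)\ge(\beta_c-\epsilon/2)|\gamma|$.

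By coarea, some set $A$ then has $|\xi(A)|\ge(\beta_c-\epsilon/2)T^{3/4}|\partial A|$. Symmetry of $\xi$ and concentration give (9), and also $\mathbb EM_n\sim\beta_cT^{3/4}$. ∎

*Remark (not used below).* Run these arguments with discs in place of squares, omitting the L's. The isotropic constant of [COP] then equals $(4a/3)^{3/4}$. Their theorem therefore identifies $a$ with the constant of the linearized problem in [OPW].

**Proof of Theorem 1(a).** The array $\hat u_n=(\hat\theta-\bar\xi)/s_n$ minimizes
$$\tfrac12\|u-\theta/s_n\|_{L^2}^2+E_n(u),$$
and $\bar\xi/s_n\to0$ in probability. Any subsequence has a further subsequence along which the conclusions of Proposition 7 hold almost surely, eventually for each $\epsilon=1/j$.

Comparison with $u=0$ bounds $\hat u_n$ in $L^2$ and in $BV$. Let $\hat u$ be an $L^1$ limit point. Part (a) and lower semicontinuity give
$$\liminf E_n(\hat u_n)\ge J_\beta(\hat u),\qquad\liminf\|\hat u_n-\theta/s_n\|_2\ge\|\hat u-f\|_2.$$
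Apply part (b) to the unique minimizer of the limit problem. It follows that $\hat u$ is that minimizer and that both terms converge. Weak convergence together with convergence of norms gives $L^2$ convergence.

The statement for constant $\theta$ follows from (10). ∎

## 6. The exact risk

We use the optimality conditions in the set form of [CG]. There are $s_{vv'}=-s_{v'v}\in[-\lambda,\lambda]$, equal to $\lambda$ when $\hat\theta_{v'}>\hat\theta_v$, such that for every $I\subset[n]^2$,
$$\sum_{v\in I}(\hat\theta_v-y_v)=\sum_{v\in I,\ v'\notin I,\ v\sim v'}s_{vv'}.\tag{11}$$
Let $\ell\to\infty$ be integers with $\ell/n\to0$.

**Large penalties.** Let $\beta>\beta_c$ and $\lambda\ge\beta(\log\ell)^{3/4}$. Partition the grid into rectangles $B$ with sides in $[\ell/2,\ell]$. On each $B$, put $z=\bar\xi_B$ if the event (10) holds at scale $\ell$, and $z=\xi$ otherwise.

Then $\mathbb Ez=0$ by symmetry, $\mathbb E\|z\|^2\le CN/\ell^2$, and $\langle\xi-z,u\rangle\le\lambda\mathrm{TV}(u)$ for all $u$. Since $y-\hat\theta$ is a subgradient of $\lambda\mathrm{TV}$ at $\hat\theta$,
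$$\begin{aligned}\|\hat\theta-\theta\|^2&\le\langle\xi,\hat\theta-\theta\rangle+\lambda\mathrm{TV}(\theta)-\lambda\mathrm{TV}(\hat\theta)\\&\le\lambda\mathrm{TV}(\theta)+\langle z,\hat\theta-\theta\rangle-\langle\xi-z,\theta\rangle.\end{aligned}$$
So $\mathcal R=\mathbb E\|\hat\theta-\theta\|^2$ satisfies
$$\mathcal R\le\lambda\mathrm{TV}(\theta)+C\sqrt{\mathcal RN/\ell^2}.\tag{12}$$

**Small penalties.** Let $\beta<\beta'<\beta_c$ and $\lambda\le\beta(\log\ell)^{3/4}$. Take $\lfloor n/\ell\rfloor^2$ disjoint squares of side $\ell$. By (9), whp at least half of them contain a set $A$ with $\xi(A)\ge\beta'(\log\ell)^{3/4}|\partial A|$.

For such $A$, (11) gives
$$\sum_A(\hat\theta-\theta)\ge\xi(A)-\lambda|\partial A|\ge c(\log\ell)^{3/4}|A|^{1/2}.$$
By Cauchy–Schwarz, whp, simultaneously for all $\theta$ and all such $\lambda$,
$$\|\hat\theta^\lambda-\theta\|^2\ge c(\log\ell)^{3/2}N/\ell^2.\tag{13}$$

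**Proof of Theorem 1(b).** Put $\kappa=(\beta/\beta_c)^{4/3}$. Use (13) with $\ell=\lfloor n^{\kappa+\epsilon}\rfloor$, and (12) with $\ell=\lfloor n^{\kappa-\epsilon}\rfloor$. ∎

**Proof of Theorem 2.** Take $\ell=\lfloor\sqrt{N/V}\rfloor$. For $\beta>\beta_c$ and $\lambda=\beta(\log\ell)^{3/4}$, (12) gives $\mathcal R\le(1+o(1))\lambda V$. Letting $\beta\downarrow\beta_c$ bounds the first quantity in the theorem from above. The second quantity is at most the first, so it remains to bound the second from below.

Fix $0<\beta<\beta_c$, $\epsilon\in(0,1)$ and an integer $m\ge\epsilon^{-2}$. Put $\lambda_0=\beta(\log\ell)^{3/4}$ and $b=4\lambda_0$.

Let $\theta$ equal $b$ at $k=\lfloor V/(4b)\rfloor$ pixels, called spikes, and $0$ elsewhere. Choose the spikes $i$ so that the boxes $B_{m+1}(i)$ are disjoint and inside the grid. Then $\mathrm{TV}(\theta)\le V$ and $kb^2\sim\lambda_0V$.

For $\lambda\le\lambda_0$, (13) gives a loss much larger than $\lambda_0V$. So let $\lambda\ge\lambda_0$. Whp all but $o(k)$ spikes satisfy $\max_{B_m(i)}\xi<\epsilon b$. We show that each such spike contributes at least $(1-\epsilon)^2b^2$ to the loss in $B_m(i)$.

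This is clear if $\hat\theta_i<\epsilon b$. Otherwise, let $I$ be the component of $\{\hat\theta\ge\hat\theta_i\}$ containing $i$. If $I\subset B_m(i)$, then (11) gives
$$\hat\theta_i\le\frac{b-\lambda|\partial I|}{|I|}+\max_{B_m(i)}\xi<\epsilon b,$$
a contradiction. So $I$ leaves $B_m(i)$, and therefore contains at least $m$ other pixels of that box. Each has error at least $\epsilon b$, and together they contribute at least $b^2$.

Thus whp $\inf_\lambda\|\hat\theta^\lambda-\theta\|^2\ge((1-\epsilon)^2-o(1))\lambda_0V$. Let $\epsilon\to0$ and $\beta\uparrow\beta_c$. ∎

*Comparison with Haar thresholding.* For dyadic $n$, at most $CV/t$ nonconstant Haar coefficients $d_j$ of $\theta$ exceed $t$ in absolute value [CDPX]. Soft thresholding at $t$ has risk at most $e^{-t^2/2}+\min(d_j^2,1+t^2)$ per coefficient [DJ]. With $t^2=2\log(N/V)$, the total risk is $O(V\sqrt{\log(N/V)})$, as claimed after Theorem 2.

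## 7. Pointwise error

The next lemma is a discrete form of the standard density estimate for almost minimal sets. A related propagation argument appears in [Z]. Write $B_k=B_k(i)$.

**Lemma 9.** Let $0<\eta<1$ and $B_{m+1}\subset[n]^2$. Suppose $|\xi(S)|\le(1-\eta)\lambda|\partial S|$ for all $S\subset B_m$. Put $\theta^*=\max_{B_m}\theta$. If $\theta^*-\eta\lambda/(2m)\le t\le\hat\theta_i$, then
$$|\{\hat\theta\ge t\}\cap B_m|\ge\eta^2m^2/9\qquad\text{and}\qquad t\le\theta^*+\frac{288\lambda}{\eta^2m}.$$

*Proof.* Let $I_k=\{\hat\theta\ge t\}\cap B_k$ and $v_k=|I_k|\ge1$. At most $v_{k+1}-v_k$ edges of $\partial I_k$ lead to a pixel with $\hat\theta\ge t$. Every other edge contributes $-\lambda$ to (11). Hence, for $k\le m$,
$$\eta\lambda|\partial I_k|+(t-\theta^*)v_k\le2\lambda(v_{k+1}-v_k).\tag{14}$$
We have $|\partial I_k|\ge4\sqrt{v_k}$ and $\sqrt{v_k}\le3m$. So $v_{k+1}-v_k\ge\eta\sqrt{v_k}$, which implies $\sqrt{v_{k+1}}\ge\sqrt{v_k}+\eta/3$. This proves the first claim.

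For the second, use (14) with $k=m$ and $v_{m+1}-v_m\le16m$. ∎

**Proof of Theorem 3(a).** By (9) for $\pm\xi$, the noise hypothesis of Lemma 9 holds with the stated probability, for some $\eta=\eta(\beta)$. If $\hat\theta_i>\max_{B_k}\theta$, apply the lemma on $B_k$ with $t=\hat\theta_i$. Then argue in the same way for $-y$. ∎

**Proof of Theorem 3(b).** The min–max formula of [CG] shows that $\hat\theta_i$ is nondecreasing in $y$ and commutes with adding constants. The extreme errors over $\Theta$ are therefore attained at $\theta_v=\pm L(|v-i|/n)^\alpha$.

By symmetry we take the minus sign. In the coordinate $z=(v-i)/r$, this signal is $\theta=-s|z|^\alpha$. We must show $\hat\theta_i/s\to-c_{\alpha,\beta}$. Positivity of $c_{\alpha,\beta}$ follows from $P_\beta(A)\ge c|A|^{1/2}$ and $\int_A|z|^\alpha\ge c|A|^{1+\alpha/2}$.

*Localization.* Fix $b>0$ and a large $R$, and let $D_R=\{|z|<R\}$. By (9), the noise hypothesis of Lemma 9 holds whp throughout $[-2R,2R]^2$. The lemma with $m=\lfloor r\rfloor$ shows that $\hat\theta<-bs$ on the annulus $R-1\le|z|\le R+1$.

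By (11), every pixel set $S$ satisfies
$$\lambda\mathrm{TV}(1_S)+\sum_S(t-y)\ge\sum_S(t-\hat\theta).$$
Equality holds for $S=\{\hat\theta\ge t\}$, and this set minimizes the right side. So it also minimizes the left side.

Take $t=-bs$. Because the annulus separates the level set, $A_n=\{\hat\theta\ge-bs\}\cap D_R$ minimizes the left side among pixel subsets of $D_R$.

*The limit problem.* Divide this functional by $r^2s$, and apply Proposition 7 on the window $[-2R,2R]^2$. Centering the noise changes the functional by $o_P(1)$.

A recovery sequence for an indicator may be truncated to $[0,1]$, because $E_n\ge0$ on all level sets. By coarea it may then be compared with $A_n$. Arguing along subsequences as in Theorem 1(a), $A_n$ converges in $L^1$ to a minimizer $A$ of
$$F(S)=P_\beta(S)+\int_S(|z|^\alpha-b)\,dz,\qquad S\subset D_{R-1}.$$

*Case $b<c_{\alpha,\beta}$.* Then $A$ is null. Suppose $\hat\theta_i\ge-bs$. Lemma 9 with $t=-bs$ and $m=\lfloor\kappa r\rfloor$, for small fixed $\kappa$, bounds the area of $A_n$ away from zero. This is a contradiction, so $\hat\theta_i<-bs$ whp.

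*Case $b>c_{\alpha,\beta}$.* For large $R$ we have $F(A)<0$, so $A$ has positive area.

Steiner symmetrization about a coordinate axis does not increase $P_\beta$, since $h_\beta$ is a norm invariant under reflection in that axis. It strictly decreases $\int_A|z|^\alpha$ unless it leaves $A$ unchanged up to a null set. So $A$ is Steiner symmetric about both axes, and hence contains almost every point of a neighbourhood of $0$.

Suppose $\hat\theta_i<-bs$. Apply Lemma 9 to $-y$ with $t=-\hat\theta_i$ and $m=\lfloor\kappa r\rfloor$, for small $\kappa$. It shows that $A_n$ misses a fixed positive area in that neighbourhood. This is a contradiction, so $\hat\theta_i\ge-bs$ whp. ∎

## 8. The correlation length

We prove Theorem 4, now with pixels of side one. The asymptotics of $\mathbb EM_n$ were shown in Corollary 8.

Put $T_c=(\lambda/\beta_c)^{4/3}$ and fix $\eta\in(0,1)$. If $\log n\sim(1-\eta)T_c$, then (9) shows that both ground states are constant whp, so $\mu_n\to1$. Since $\mu_n$ is nonincreasing in $n$, it remains to prove $\mu_n\to0$ for some $n$ with $\log n\sim(1+\eta)T_c$.

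For a finite set $A$, let $F(S)=\lambda|\partial S|-\xi(S\cap A)$, where $S$ is the set of plus spins. Define
$$G(A)=\min_{S\subset A}F(S)-\min_{S\supset A^c}F(S).$$
The function $G(A)$ is odd in $\xi$. Its derivative in $\xi_v$ is the indicator that $v\in Z(A)$, where $Z(A)\subset A$ is the set on which the two ground states differ.

The standard monotonicity in boundary conditions gives $Z(A')\cap A\subset Z(A)$ for $A\subset A'$. In particular, $\mathbb P(v\in Z(A))\ge\mu_n$ for $v\in A\subset[n]^2$.

Fix $\kappa>0$, and choose $\beta>\beta_c$ with $h_\beta\le\kappa\beta/4$ on the unit circle. Put
$$r=\big\lfloor e^{(\lambda/\beta)^{4/3}}\big\rfloor,\qquad d=r\lceil\log r\rceil,\qquad K=\lfloor\eta T_c/4\rfloor.$$
Round $n$ down to a multiple of $r$, which can only increase $\mu_n$. Tile the grid by $r\times r$ blocks. For large $\lambda$ we have $16^K\le n/d$.

We construct a random set $A$ and bound $\mathbb EG(A)$ from both sides. Step 1 adapts the construction of [DW]. Step 2 is the new ingredient: it replaces the bare tension $\lambda$ by the renormalized one. Its use of submodularity is in the spirit of [AP].

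### Step 1: a set on which $G$ is large

For $f:[0,n]\to[0,\infty)$, let $A_f$ be the union of the blocks whose centres lie above the graph of $f$. For each 16-adic interval $I\subset[0,n]$ of generation $0,\dots,K-1$, let $\phi_I$ be the tent function on $I$ with slopes $\pm K^{-1/2}$.

Start with $f=0$ and process the intervals one at a time, longest first. At step $I$, let $P_I$ be the union of the blocks whose centres lie over the middle half of $I$, between $f+\phi_I/2$ and $f+\phi_I$. The tent heights are much larger than $r$, so $|P_I|\ge cK^{-1/2}|I|^2$. If $\xi(P_I)<0$, accept $I$ and replace $f$ by $f+\phi_I$.

Let $A$ be the final set $A_f$. The functions $\phi_I'$ are orthogonal, so $\int f'^2\le n$. Hence $|\partial A|\le Cn$ deterministically. Also $|f'|\le K^{1/2}$ and $f\le nK^{-1/2}$.

Later tents over an interval $I$ sum to at most $\frac1{15}\max\phi_I$. It follows that the sets $P_I$ are disjoint. Moreover, at step $I$, the earlier accepted sets lie outside $A_f$, and the earlier rejected sets lie inside $A_{f+\phi_I}$.

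Condition on the earlier decisions, and let $\Xi=G(A_{f+\phi_I})-G(A_f)$. This does not depend on the noise outside $A_f$. By monotonicity of $Z$, it is nondecreasing in the noise on $A_{f+\phi_I}$.

Conditioning on a rejection amounts to replacing the mean of $\xi$ on that set by its absolute value. This can only raise the coordinates. So the conditional expected gain at step $I$ is at least $\mathbb E[\Xi\,1_{\{\xi(P_I)<0\}}]$, computed for unconditioned noise with $f$ held fixed.

For that noise, put $p=|P_I|^{1/2}$, $X=\xi(P_I)/p$ and $g(X)=-\mathbb E[\Xi\mid X]$. Then $g$ is odd, $0\le g'\le p$, and $\mathbb Eg'(X)\ge\mu_np$. Gaussian integration by parts and Cauchy–Schwarz give
$$(\mu_np)^2\le\big(\mathbb EXg(X)\big)^2\le\mathbb E|g(X)|\cdot p\,\mathbb E|X|^3\le2p\,\mathbb E|g(X)|.$$
The gain is therefore at least $\frac12\mathbb E|g(X)|\ge\mu_n^2p/4$. Since $\mathbb EG(A_0)=0$, summing over $I$ yields
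$$\mathbb EG(A)\ge c\mu_n^2K^{3/4}n.\tag{15}$$

### Step 2: $G$ is small on every possible outcome

For $j=1,2$ put
$$A^{(j)}=(A+jd\,e_2)\cap\big([jd,n-jd]\times[0,n-jd]\big),\qquad Y=A\setminus A^{(2)}.$$
We claim that whp the following hold, simultaneously for all possible outcomes $A$.

1. $\xi(A\setminus A^{(1)})\le Cn$.
2. Any two adjacent block corners are joined by a lattice path with $|\gamma|\le2\Lambda r$ and $\lambda|\gamma|-W(\gamma)\le\kappa\lambda r$.
3. $|\xi(B)|\le\lambda|\partial B|$ for all $B\subset Y$.

For the first claim, there are at most $2^{n/d}$ outcomes, and each sum has variance at most $4dn$. A union bound applies.

For the second, Lemma 6(b) at scale $r$ gives the bound whp for one pair, with $\kappa/2$ in place of $\kappa$. By concentration, the failure probability for $\kappa$ is at most $e^{-c\lambda^2}$. There are only $e^{O(\lambda^{4/3})}$ pairs.

For the third, every pixel of $Y$ is within distance $2d$ of $A^c$ along its row or column. So $|B|\le2d|\partial B|$ for $B\subset Y$. Cut $B$ along a grid of mesh $d\lceil\log r\rceil$. Averaging over shifts, some such grid increases the total boundary by a factor of only $1+O(1/\log r)$. The cells have side $r^{1+o(1)}$ and $\beta>\beta_c$. So (9), with a union bound over all cells, proves the claim.

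Assume the three claims. Replace each block edge of $\partial A^{(1)}$ by the path from claim 2, and put $u=1_{A^{(1)}}+\sum w_\gamma$. Since $d/K^{1/2}\gg r$, we have $u=1$ on $A^{(2)}$ and $u=0$ outside $A$.

Let $U=\{u\ge1\}$. The sets $\{u\ge j\}$ for $j\ge2$ and $\{u\le-j\}$ for $j\ge1$ all lie in $Y$. Coarea on $\mathbb Z^2$ and the three claims give
$$\lambda|\partial U|+\xi(A\setminus U)\le\lambda\mathrm{TV}(u)+\langle\xi,1_A-u\rangle\le C\kappa\lambda n+Cn,$$
with $C$ absolute.

Let $S^+$ minimize $F$ over $S\supset A^c$. The complement of $S^+\cup U$ lies in $Y$, so claim 3 gives $F(S^+\cup U)\ge-\xi(A)$. By submodularity of $F$,
$$\begin{aligned}G(A)&\le F(S^+\cap U)-F(S^+)\\&\le F(U)-F(S^+\cup U)\\&\le\lambda|\partial U|+\xi(A\setminus U).\end{aligned}$$
On the exceptional event, the same computation with $U=A$ gives $G(A)\le\lambda|\partial A|\le C\lambda n$. Hence
$$\mathbb EG(A)\le(C\kappa+o(1))\lambda n.\tag{16}$$

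Since $K^{3/4}\ge c\eta^{3/4}\lambda$, (15) and (16) give $\limsup\mu_n^2\le C\kappa\eta^{-3/4}$. As $\kappa$ is arbitrary, $\mu_n\to0$. This proves Theorem 4. ∎

## References

[A] B. Andrews, Contraction of convex hypersurfaces by their affine normal, *J. Differential Geom.* 43 (1996); and Evolving convex curves, *Calc. Var. PDE* 7 (1998).

[AGLM] L. Alvarez, F. Guichard, P.-L. Lions, J.-M. Morel, Axioms and fundamental equations of image processing, *Arch. Rational Mech. Anal.* 123 (1993).

[AP] M. Aizenman, R. Peled, A power-law upper bound on the correlations in the 2D random field Ising model, *Comm. Math. Phys.* 372 (2019).

[CDPX] A. Cohen, R. DeVore, P. Petrushev, H. Xu, Nonlinear approximation and the space $BV(\mathbb R^2)$, *Amer. J. Math.* 121 (1999).

[CG] S. Chatterjee, D. Ghoshal, Pointwise minmax representations for total variation denoising on graphs, arXiv:2611.25287.

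[COP] X. Cheng, F. Otto, M. Palmieri, Asymptotics of a planar isoperimetric problem with a white-noise volume term, arXiv:2609.08726.

[DJ] D. Donoho, I. Johnstone, Ideal spatial adaptation by wavelet shrinkage, *Biometrika* 81 (1994).

[DW] J. Ding, M. Wirth, Correlation length of the two-dimensional random field Ising model via greedy lattice animal, *Duke Math. J.* 172 (2023); arXiv:2011.08768.

[HR] J.-C. Hütter, P. Rigollet, Optimal rates for total variation denoising, *COLT* (2016).

[LS] T. Leighton, P. Shor, Tight bounds for minimax grid matching with applications to the average case analysis of algorithms, *Combinatorica* 9 (1989).

[OPW] F. Otto, M. Palmieri, C. Wagner, On minimizing curves in a Brownian potential, arXiv:2503.12471.

[ROF] L. Rudin, S. Osher, E. Fatemi, Nonlinear total variation based noise removal algorithms, *Physica D* 60 (1992).

[SWT] V. Sadhanala, Y.-X. Wang, R. Tibshirani, Total variation classes beyond 1d: minimax rates, and the limitations of linear smoothers, *NeurIPS* (2016).

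[Z] T. Zhang, Elementwise error, risk, and level-set geometry for two-dimensional total variation denoising, arXiv:2611.40270.
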